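\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{que}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\GKdim}{GKdim}
\newcommand{\kk}{\Bbbk}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fy}{\mathfrak y}

\begin{document}

\title{Connected Hopf algebras that have a semisimple primitive part}
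\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the connected Hopf algebras that have a semisimple primitive part and contain no noncommutative free subalgebra. They are exactly the tensor products of an enveloping algebra with finitely many Yangians. No assumption on generators, gradings or Gelfand-Kirillov dimension is made. It follows that a noetherian connected Hopf algebra with semisimple primitive part is an enveloping algebra. We also answer negatively a question of Hu and Wu on iterated crossed products.
\end{abstract}

\maketitle

\section{Introduction}
A basic problem about a connected Hopf algebra $H$ is how far it is determined by its primitive part, the Lie algebra $P(H)$. We work over an algebraically closed field $\kk$ of characteristic $0$. For cocommutative $H$ the Milnor-Moore-Cartier-Kostant Theorem gives $H=U(P(H))$ \cite[Theorem 5.6.5]{Mon}. Beyond this case, classifications have mostly been obtained by bounding the size of $H$. They cover GK-dimension at most $4$ \cite{Zh,WZZ}, where $H$ is always an iterated Hopf Ore extension of $U(P(H))$. The umbrella Hopf algebras of Hu and Wu \cite{HW} show that this description fails in GK-dimension $8$. These examples can still be assembled from enveloping algebras, which led to the following question \cite[\S5.2]{HW}.

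\begin{que}\label{q1}
Can every connected Hopf algebra be obtained from finitely many enveloping algebras by forming crossed products of Hopf algebras?
\end{que}

A second question is the connected case of \cite[Question 2]{AHV}.

\begin{que}\label{q2}
Does every noetherian connected Hopf algebra have finite GK-dimension?
\end{que}

In this paper we fix the primitive part instead of the GK-dimension, and we take it to be semisimple. Semisimple Lie algebras are always finite-dimensional. It turns out that the Milnor-Moore-Cartier-Kostant Theorem then survives without cocommutativity, provided that one excludes free subalgebras and admits Drinfeld's Yangians $Y(\fb)$.

\begin{theorem}[Theorem \ref{main}]\label{intro}
Let $H$ be a connected Hopf algebra such that $P(H)$ is semisimple. Then exactly one of the following holds.
\begin{enumerate}
\item $H$ is not an Ore domain, and so contains a free algebra on two generators.
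\item There is a decomposition into ideals $P(H)=\fa\oplus\fb_1\oplus\cdots\oplus\fb_m$, with $m\ge0$ and each $\fb_i$ simple, such that as Hopf algebras
\[H\cong U(\fa)\otimes Y(\fb_1)\otimes\cdots\otimes Y(\fb_m).\]
\end{enumerate}
\end{theorem}

In particular, a simple Lie algebra $\fb$ is the primitive part of exactly two connected Hopf algebras of subexponential growth, namely $U(\fb)$ and $Y(\fb)$. Drinfeld \cite{Dr} characterized $Y(\fb)$ as the unique homogeneous quantization of the Lie bialgebra $\fb[t]$. In Theorem \ref{intro} the current algebra, its cobracket and its grading all belong to the conclusion.

In Section 2 we pass from Hopf algebras to Lie bialgebras by the Etingof-Kazhdan equivalence \cite{EK,EE}. It is known that this equivalence has a conilpotent form without a formal parameter (see for instance \cite{Kal}), and we derive the version that we need. In Section 3 we determine the associated graded Lie bialgebra. The use of local Lie algebras and of contragredient subalgebras of rank $2$ goes back to Kac \cite{Kac68}. The classification of simple graded Lie algebras by Kac and Mathieu \cite{Kac68,Ma92} assumes polynomial growth. An invariant form of degree $-1$ allows us to do without that assumption and without their classification. Theorem \ref{intro} is proved in Section 4.

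In Section 5 we return to the two questions. Corollary \ref{noeth} answers Question \ref{q2} positively when $P(H)$ is semisimple, and for a larger class of primitive parts that includes those of the umbrella Hopf algebras $\mathrm{UM}(2s,2s)$. We do not settle Question \ref{q2} in general. Its cocommutative case is the Sierra-Walton conjecture \cite{SW,Ma26}. Example \ref{counter} answers Question \ref{q1} negatively, already in finite GK-dimension.

\section{Preliminary}
Let $H$ be a connected Hopf algebra, with augmentation ideal $H^+$ and coradical filtration $\{F_mH\}$. Elements of $F_mH\setminus F_{m-1}H$ have \emph{order} $m$. For $u\in H^+$ put $\overline\Delta u=\Delta u-u\otimes1-1\otimes u$. Then $u\in F_mH$ if and only if the $m$-fold iterate of $\overline\Delta$ kills $u$. If $P(H)$ is finite-dimensional, then so is each $F_mH$. Our reference for Hopf algebras is \cite{Mon}.

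The graded Hopf algebra $\gr H$ is commutative \cite[Proposition 6.4]{Zh}. By the Hopf-Leray theorem it is a polynomial algebra on homogeneous generators. In particular $H$ is a domain.

\begin{lemma}\label{weight}
If $\dim P(H)<\infty$, then $H$ has an exhaustive Hopf filtration $\kk=W_0\subseteq W_1\subseteq\cdots$ by finite-dimensional subspaces such that $\gr_WH$ is the enveloping algebra of an abelian Lie algebra.
\end{lemma}
\begin{proof}
Lift homogeneous polynomial generators of $\gr H$ to elements $z_i\in H^+$ of order $o_i$. The ordered monomials in the $z_i$ of total order at most $m$ form a basis of $F_mH$. Give $z_i$ the weight $2o_i-1$, and let $W_n$ be spanned by the ordered monomials of weight at most $n$. Then $F_mH\cap H^+\subseteq W_{2m-1}$ for $m\ge1$.

The commutator $[z_i,z_j]$ lies in $F_{o_i+o_j-1}H\cap H^+$, so it has smaller weight than $z_iz_j$. By induction on the weight and the number of inversions, every word of weight $n$ lies in $W_n$. Hence $W$ is an algebra filtration and $\gr_WH$ is a polynomial algebra. Finally
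\[\overline\Delta z_i\in\sum_{a+b=o_i}(F_aH\cap H^+)\otimes(F_bH\cap H^+)\]
has weight at most $2o_i-2$. So the symbol of $z_i$ is primitive.
\end{proof}

\begin{definition}
Let $(\fg,[-,-],\delta)$ be a Lie bialgebra, and let $\fg^*=\gamma_1\supseteq\gamma_2\supseteq\cdots$ be the lower central series of the dual Lie algebra. Denote by $\fg_{(n)}\subseteq\fg$ the annihilator of $\gamma_{n+1}$. We call $\fg$ \emph{conilpotent} if $\fg=\bigcup_n\fg_{(n)}$, and we write $P(\fg)=\fg_{(1)}=\ker\delta$.
\end{definition}

\begin{lemma}\label{layers}
Let $\fg$ be conilpotent and $m,n\ge1$.
\begin{enumerate}
\item $x\in\fg_{(n)}$ if and only if $\delta x\in\sum_{i+j=n}\fg_{(i)}\otimes\fg_{(j)}$.
\item $[\fg_{(m)},\fg_{(n)}]\subseteq\fg_{(m+n-1)}$.
\item If $P(\fg)$ is finite-dimensional, then so is each $\fg_{(n)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both conditions in (1) say that $\delta x$ vanishes on $\gamma_i\otimes\gamma_j$ whenever $i+j>n$. Statement (2) follows from (1) and the identity $\delta[x,y]=x\cdot\delta y-y\cdot\delta x$, by induction on $m+n$. Statement (3) follows from (1) by induction on $n$.
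\end{proof}

Consequently
\[L(\fg)=\bigoplus_{i\ge0}L_i,\qquad L_i=\fg_{(i+1)}/\fg_{(i)},\]
is a Lie bialgebra. Its bracket has degree $0$. Its cobracket has degree $-1$ and is injective on $L_i$ for $i\ge1$.

Recall that a \emph{quantized enveloping algebra} is a topologically free Hopf algebra over $\kk[[\hbar]]$ that is an enveloping algebra modulo $\hbar$.

\begin{theorem}[{\cite[\S1 and Theorem 2.1]{EK}, see also \cite{EE}}]\label{EK}
There is an equivalence $Q$ from the category of topologically free Lie bialgebras $\fq$ over $\kk[[\hbar]]$ with $\delta\equiv0\pmod\hbar$ to the category of quantized enveloping algebras, with the following properties.
\begin{enumerate}
\item As a module, $Q(\fq)$ is the $\hbar$-adic completion of the symmetric algebra $S(\fq)$, and $Q(f)=S(f)$.
\item The product and coproduct are given by universal series. In each symmetric degree, the $n$th term is a rational linear combination of composites of permutations, brackets and exactly $n$ cobrackets.
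\item The terms with $n=0$ give $U(\fq)$ under symmetrization. On $\fq$, the term of $\Delta-\Delta^{\mathrm{op}}$ with $n=1$ is $\delta$.
\end{enumerate}
\end{theorem}

Let $\fg$ be a conilpotent Lie bialgebra over $\kk$. A basis of $\fg$ is \emph{adapted} if it contains a basis of every $\fg_{(n)}$. Give a basis element in $\fg_{(n)}\setminus\fg_{(n-1)}$ the \emph{weight} $2n-1$ and the \emph{level} $n-1$. This defines two filtrations on $S(\fg)$. By Lemma \ref{layers}, every bracket and every cobracket lowers the weight. Brackets do not raise the level, and every cobracket lowers it.

Apply Theorem \ref{EK} to $\fg[[\hbar]]$ with cobracket $\hbar\delta$. Since cobrackets lower the weight, products and coproducts of elements of $S(\fg)$ are polynomial in $\hbar$. Setting $\hbar=1$ gives a bialgebra structure on $S(\fg)$, which we denote by $Q(\fg)$. The weight filtration is a coalgebra filtration starting with $\kk$. Thus $Q(\fg)$ is a connected Hopf algebra. If $\delta=0$, then $Q(\fg)=U(\fg)$.

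\begin{proposition}\label{dictionary}
Let $\fg$ and $\fg'$ be conilpotent Lie bialgebras.
\begin{enumerate}
\item For the weight filtration, $\gr Q(\fg)$ is the polynomial algebra on an adapted basis. In particular $\GKdim Q(\fg)=\dim\fg$.
\item For the level filtration, $\gr Q(\fg)=U(L(\fg))$. Moreover $P(Q(\fg))=P(\fg)$.
\item $Q(\fg\oplus\fg')\cong Q(\fg)\otimes Q(\fg')$.
\item Every connected Hopf algebra $H$ with $\dim P(H)<\infty$ is isomorphic to $Q(\fg)$ for some conilpotent $\fg$.
\end{enumerate}
\end{proposition}
\begin{proof}
Both associated graded Hopf algebras are read off from Theorem \ref{EK}(2),(3). Let $u$ be a primitive element of level $i$. Its symbol is primitive in $U(L(\fg))$, so it lies in $L_i$. The component of $(\Delta-\Delta^{\mathrm{op}})u=0$ of level $i-1$ is the cobracket of this symbol. Hence $i=0$. So $u$ is a primitive element of $U(P(\fg))$, that is, $u\in P(\fg)$. This proves (1) and (2).

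(3) Let $p,p'$ be the projections of $\fg\oplus\fg'$. The algebra map $(Q(p)\otimes Q(p'))\Delta$ is bijective by (1). It restricts to the natural inclusions on the Hopf subalgebras $Q(\fg)$ and $Q(\fg')$, which generate $Q(\fg\oplus\fg')$. So it is a Hopf algebra map.

(4) Let $R=\bigoplus_nW_n\hbar^n$ be the Rees algebra of the filtration in Lemma \ref{weight}. Its $\hbar$-adic completion $\widehat R$ is a quantized enveloping algebra, so we may identify $\widehat R$ with some $Q(\fq)$. For $\lambda\in\kk^\times$ let $\phi_\lambda$ be the automorphism of $\widehat R$ acting as $\lambda^n$ on $W_n\hbar^n$. It is semilinear for $\hbar\mapsto\lambda\hbar$. The universal series do not involve $\hbar$, so $Q$ commutes with this change of scalars. As $Q$ is fully faithful, $\phi_\lambda$ is induced by a semilinear Lie bialgebra automorphism of $\fq$.

The closed submodule $\fq\subseteq\widehat R$ is therefore stable under all $\phi_\lambda$. Modulo any power of $\hbar$, an element of $\widehat R$ has only finitely many homogeneous components. It follows that $\fq$ is the completion of
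\[\fq'=\bigoplus_{n\ge1}(\fq\cap W_n\hbar^n).\]
This is a free graded $\kk[\hbar]$-module with homogeneous bracket and cobracket. Taking finite sums of homogeneous elements in $\widehat R=Q(\fq)$ gives $R=S(\fq')$, with operations given by the universal series. Put $\fg=\fq'/(\hbar-1)\fq'$. The cobracket of $\fq'$ is divisible by $\hbar$, so the cobracket of $\fg$ lowers the induced positive filtration. Hence $\fg$ is conilpotent, and $H=R/(\hbar-1)R=Q(\fg)$.
\end{proof}

\section{Graded doubles}
In this section $\fg$ is a conilpotent Lie bialgebra such that $\fs=P(\fg)$ is semisimple, and $L=L(\fg)$. We call $L$ \emph{small} if no two homogeneous elements of $L$ freely generate a free Lie algebra. Our aim is to determine $L$ when it is small.

The spaces $L_i$ are finite-dimensional, so we can form the graded Drinfeld double
\[\fd=L\oplus L^*=\bigoplus_{i\in\mathbb Z}\fd_i,\qquad \fd_i=L_i,\quad\fd_{-i-1}=L_i^*\quad(i\ge0).\]
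It is a graded Lie algebra. It has a nondegenerate invariant symmetric form $\langle-,-\rangle$ pairing $\fd_i$ with $\fd_{-i-1}$, and
\[\langle x,[\xi,\eta]\rangle=\langle\delta x,\xi\otimes\eta\rangle\qquad(x\in L,\ \xi,\eta\in L^*).\]
Since $\delta$ is injective in positive degrees, $L^*$ is generated by $\fd_{-1}$. Thus $\fd_{-i-1}=[\fd_{-1},\fd_{-i}]$ for $i\ge1$. By invariance of the form,
\begin{equation}\label{trans}
x\in\fd_i,\quad i\ge1,\quad[x,\fd_{-1}]=0\quad\Longrightarrow\quad x=0.
\end{equation}

Fix a nondegenerate invariant symmetric form $\kappa$ on $\fs$, equal to the trace form on each simple ideal $\mathfrak{sl}_N$. For $x\in\fs$ write $xt^{-1}$ for $\kappa(x,-)\in\fd_{-1}$. Fix a Cartan subalgebra $\fh$ and root vectors $x_\beta$ with $\kappa(x_\beta,x_{-\beta})=1$. In this section weights are taken with respect to $\fh$.

The first lemma is our source of free subalgebras.

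\begin{lemma}\label{free}
Let $n\ge1$, $e_1,e_2\in\fd_n$, $f_1,f_2\in\fd_{-n}$ and $h_1,h_2\in\fh$. Suppose that
\[[e_i,f_j]=\delta_{ij}h_i,\qquad[h_i,e_j]=a_{ij}e_j,\qquad[h_i,f_j]=-a_{ij}f_j,\]
where $A=(a_{ij})$ is one of
\[A_{\rm I}=\begin{pmatrix}0&-1\\-1&0\end{pmatrix},\qquad
A_{\rm II}=\begin{pmatrix}-1&-1\\-1&-1\end{pmatrix},\qquad
A_{\rm III}=\begin{pmatrix}2&-4\\-4&-4\end{pmatrix}.\]
Then $L$ is not small.
\end{lemma}
\begin{proof}
Let $\mathfrak n_+(A)$ be the positive part of the contragredient Lie algebra of $A$. A Lie polynomial of degree $m$ in its two generators vanishes if it is killed by all products of $m-1$ operators $\ad f_i$ \cite[Lemma 1.5]{Kac}. The values of these products are linear combinations of the generators, with coefficients that depend only on the polynomial and on $A$. The elements $e_1,e_2\in L$ are linearly independent and have the same degree. So every relation between them also holds in $\mathfrak n_+(A)$, and the subalgebra they generate maps onto $\mathfrak n_+(A)$.

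All three matrices define generalized Kac-Moody algebras, so $\mathfrak n_+(A)$ is presented by the Serre relations \cite{Bor}, \cite[Theorem 11.13.1]{Kac}. For $A_{\rm I}$ and $A_{\rm II}$ there are no relations. For $A_{\rm III}$ the only relation is $(\ad e_1)^5e_2=0$. By Lazard elimination, the elements $(\ad e_1)^je_2$ with $0\le j\le4$ then generate a free Lie algebra freely. In all cases, $e_2$ and $[e_1,e_2]$ generate a free Lie algebra in $\mathfrak n_+(A)$, and hence in $L$.
\end{proof}

We identify $L_1$ with a submodule of $\Lambda^2\fs$ by means of $\delta$, where $a\wedge b=a\otimes b-b\otimes a$. The bracket $L_1\times\fd_{-1}\to\fs$ is then the restriction of
\begin{equation}\label{local}
[a\wedge b,\,xt^{-1}]=\kappa(a,x)b-\kappa(b,x)a.
\end{equation}
This identifies $\Lambda^2\fs$ with the skew endomorphisms of $\fs$. For $b\in\fs$ denote by $bt\in\Lambda^2\fs$ the element that corresponds to $\ad b$.

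\begin{lemma}\label{first}
If $L$ is small, then $L_1=\fb t$ for an ideal $\fb$ of $\fs$.
\end{lemma}
\begin{proof}
Let $\fs_i$ be the simple ideals of $\fs$, and let $X_i$ be the kernel of the bracket $\Lambda^2\fs_i\to\fs_i$. Then
\[\Lambda^2\fs=\bigoplus_i\fs_it\ \oplus\ \bigoplus_iX_i\ \oplus\ \bigoplus_{i<j}\fs_i\wedge\fs_j.\]
By \cite{Kos}, $X_i$ is the direct sum of the simple modules generated by the vectors $x_\theta\wedge x_{\theta-\alpha}$. Here $\theta$ is the highest root of $\fs_i$, and $\alpha$ runs over the simple roots for which $\theta-\alpha$ is a root. So $X_i$ is zero for $\mathfrak{sl}_2$, has two summands for $\mathfrak{sl}_N$ with $N\ge3$, and is simple otherwise. In particular $\Lambda^2\fs$ is multiplicity free, and it suffices to exclude the following two cases.

\begin{itemize}
\item \emph{Case $L_1\supseteq\fs_i\wedge\fs_j$ with $i\ne j$, or $L_1\supseteq X_i$ with $\fs_i$ not of type $A$.}

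Choose distinct simple roots $\beta_1,\beta_2$ and $h_1,h_2\in\fh$ with
\[\beta_1(h_1)=\beta_2(h_2)=0,\qquad\beta_2(h_1)=\beta_1(h_2)=-1.\]
For $X_i$, make all these choices inside $\fs_i$. For $\fs_i\wedge\fs_j$, take $\beta_1,h_2$ from $\fs_i$ and $\beta_2,h_1$ from $\fs_j$. Then $e_r=x_{\beta_r}\wedge h_r$ lies in $L_1$ for $r=1,2$. Put $f_r=x_{-\beta_r}t^{-1}$. By \eqref{local}, Lemma \ref{free} applies with $A_{\rm I}$.

\item \emph{Case $\fs_i\cong\mathfrak{sl}_N$ with $N\ge3$, and $L_1$ contains a summand of $X_i$.}

The outer automorphism exchanges the two summands. Using the Weyl group as well, we may assume that $E_{ab}\wedge E_{ac}\in L_1$ for all distinct $a,b,c$. Acting by $E_{ba}$ gives
\[u_{abc}=E_{ac}\wedge(E_{aa}-E_{bb})+E_{ab}\wedge E_{bc}\in L_1.\]
Put
\[e_1=u_{123},\quad e_2=u_{231},\quad f_1=2E_{31}t^{-1},\quad f_2=-4E_{12}t^{-1}.\]
By \eqref{local}, $[e_1,f_2]=[e_2,f_1]=0$, $h_1=2(E_{11}-E_{22})$ and $h_2=-4(E_{22}-E_{33})$. The weights of $e_1$ and $e_2$ are $\varepsilon_1-\varepsilon_3$ and $\varepsilon_2-\varepsilon_1$. So Lemma \ref{free} applies with $A_{\rm III}$.\qedhere
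\end{itemize}
\end{proof}

Write $\fs=\fa\oplus\fb$ as a sum of ideals. Consider the graded Lie algebra
\begin{equation}\label{model}
(\fa\ltimes\fa t^{-1})\oplus\fb[t,t^{-1}],\qquad\langle xt^i,yt^j\rangle=\delta_{i+j,-1}\,\kappa(x,y),
\end{equation}
in which $\fa t^{-1}$ is abelian. Its nonnegative and negative parts form a Manin triple. This makes
\[\fy=\fa\oplus\fb[t]\]
a Lie bialgebra, whose cobracket vanishes on $\fs$ and is injective on $t\fb[t]$. The algebra \eqref{model} also satisfies \eqref{trans}.

\begin{lemma}\label{current}
Suppose $L_1=\fb t$. Then $L_0+L_1$ generates a Lie sub-bialgebra of $L$ isomorphic to $\fy$. Under this identification $[bt^i,xt^{-1}]=[b,x]t^{i-1}$ for $b\in\fb$, $x\in\fs$ and $i\ge1$.
\end{lemma}
\begin{proof}
The algebras $\fd$ and \eqref{model} have the same components of degrees $-1,0,1$, with the same brackets within this range. By \eqref{trans}, a Lie polynomial of degree $i\ge1$ in elements of $\fb t$ vanishes in either algebra if and only if all its $i$-fold brackets with $\fs t^{-1}$ vanish. By the Jacobi identity, these brackets are computed from the common components alone. This gives the isomorphism of Lie algebras and the formula. The two cobrackets are $1$-cocycles that agree on generators, so they coincide.
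\end{proof}

It remains to rule out further generators in higher degrees.

\begin{proposition}\label{graded}
If $L$ is small, then $L=\fa\oplus\fb[t]$ as a Lie bialgebra, for some decomposition $\fs=\fa\oplus\fb$ into ideals.
\end{proposition}
\begin{proof}
By Lemmas \ref{first} and \ref{current} we have $\fy\subseteq L$. Suppose $\fy\ne L$, and let $n\ge2$ be minimal with $\fy_n\ne L_n$. Let $M\subseteq\fd_{-n-1}$ be the orthogonal space of $\fy_n$. It is a nonzero $\fs$-module. For $y\in\fb t$, $w\in M$ and $x\in L_{n-1}=\fy_{n-1}$ we have $\langle[y,w],x\rangle=-\langle w,[y,x]\rangle=0$. As $\fb t$ generates $t\fb[t]$, it follows that
\begin{equation}\label{kill}
[t\fb[t],M]=0.
\end{equation}
The restriction map $L^*\to\fy^*$ is bijective in degrees $\ge-n$. We use it to identify $\fd_{-j}$ with $\fb t^{-j}$ for $2\le j\le n$.

\smallskip
\emph{Case 1: $\fb$ acts trivially on $M$.} Since $L_n/\fy_n\cong M^*$, there is a nonzero $\fb$-invariant $v\in L_n$. The form $\omega(\xi,\eta)=\langle v,[\xi,\eta]\rangle$ on $L^*$ is $\fb$-invariant. So it does not pair distinct simple ideals of $\fb$, nor $\fa t^{-1}$ with $\fb t^{-n}$. For $x,y$ in a fixed simple ideal of $\fb$, it has the form
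\[\omega(xt^{-i},yt^{-(n+1-i)})=c_i\,\kappa(x,y),\qquad1\le i\le n.\]
Antisymmetry gives $c_{n+1-i}=-c_i$. For $1\le i\le n-1$, the Jacobi identity for $xt^{-1}$, $yt^{-i}$, $zt^{-(n-i)}$ gives
\[(c_{i+1}+c_n+c_{n+1-i})\,\kappa([x,y],z)=0,\]
that is, $c_{i+1}=c_1+c_i$. Hence $nc_1=c_n=-c_1$, and $c_1=0$. Thus $v$ is orthogonal to $[\fd_{-1},\fd_{-n}]=\fd_{-n-1}$, a contradiction.

\smallskip
\emph{Case 2: $\fb$ acts nontrivially on $M$.} The weights of $M$ lie in the root lattice, because $L^*$ is generated by $\fd_{-1}$. So $M$ is generated by its zero weight space. That space is not killed by all root vectors of $\fb$. Hence there are a root $\beta$ of $\fb$ and a nonzero $w\in M$ of weight $-\beta$. By $\mathfrak{sl}_2$-theory $[w,x_\beta]\ne0$. Choose $v\in L_n$ of weight zero with $\langle v,[w,x_\beta]\rangle=1$. Then $[v,w]\in\fd_{-1}$ has weight $-\beta$ and pairs to $1$ with $x_\beta$. So $[v,w]=x_{-\beta}t^{-1}$.

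Let $h_\beta=[x_\beta,x_{-\beta}]$ and $h=h_\beta/\beta(h_\beta)$. Put
\[e_1=x_\beta t^{n+1},\qquad e=[x_\beta t,v],\qquad f=(\ad ht^{-1})^n(x_{-\beta}t^{-1}).\]
The elements $e_1,e\in\fd_{n+1}$ have weight $\beta$, and $f,w\in\fd_{-n-1}$ have weight $-\beta$. The bracket $[e_1,f]$ expands into successive brackets of $e_1$ with $n+1$ elements of $\fd_{-1}$. By Lemma \ref{current} it can be computed in \eqref{model}. Together with \eqref{kill}, this gives
\[[e_1,f]=h_\beta,\qquad[e_1,w]=0,\qquad[e,w]=[x_\beta t,[v,w]]=h_\beta.\]

We claim that $[e,f]\in\fh$ is a multiple of $h_\beta$. Let $z\in\fh$ with $\beta(z)=0$. Since $\langle bt,[xt^{-1},zt^{-1}]\rangle=\kappa(b,[x,z])$, the element $zt^{-1}$ commutes with $ht^{-1}$ and with $x_{-\beta}t^{-1}$. So it commutes with $f$, and
\[\kappa([e,f],z)=\langle e,[f,zt^{-1}]\rangle=0.\]
This proves the claim. Write $[e,f]=c\,h_\beta$ and put
\[e_2=e-c\,e_1,\qquad f_1=-f/\beta(h_\beta),\qquad f_2=-w/\beta(h_\beta).\]
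Lemma \ref{free} now applies with $h_1=h_2=-h$ and the matrix $A_{\rm II}$. This contradicts smallness.
\end{proof}

\section{Enveloping algebras and Yangians are the only Ore examples}
We first show that the graded Lie bialgebra found above has no nontrivial lifting.

\begin{proposition}\label{lift}
Let $H$ be a connected Hopf algebra such that $\fs=P(H)$ is semisimple. If $H$ is a left Ore domain, then
\[H\cong U(\fa)\otimes Q(\fb_1[t])\otimes\cdots\otimes Q(\fb_m[t])\]
for a decomposition $\fs=\fa\oplus\fb_1\oplus\cdots\oplus\fb_m$ into ideals with each $\fb_i$ simple.
\end{proposition}
\begin{proof}
By Proposition \ref{dictionary}, $H=Q(\fg)$ with $P(\fg)=\fs$, and $H$ has a filtration with associated graded algebra $U(L)$, where $L=L(\fg)$. Suppose that homogeneous elements $x,y\in L$ freely generate a free Lie algebra. By the PBW theorem $U(L)$ is a free right module over the free algebra $\kk\langle x,y\rangle$. Hence $U(L)x\cap U(L)y=0$. Since $U(L)$ is a domain, taking symbols shows that $H\tilde x\cap H\tilde y=0$ for lifts $\tilde x,\tilde y\in H$. This contradicts the Ore condition. So $L$ is small, and $L=\fy=\fa\oplus\fb[t]$ by Proposition \ref{graded}.

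We claim that $\fg\cong\fy$. Write $t\fb[t]=F/I$, where $F=\bigoplus_{i\ge1}F_i$ is the free Lie algebra on $\fb t$. Choose an $\fs$-linear splitting $\fb t=L_1\to\fg_{(2)}$. It extends to a Lie algebra map $\psi:\fs\ltimes F\to\fg$. Put $F_0=\fs$. Then $\psi(F_i)\subseteq\fg_{(i+1)}$, and the induced map $F_i\to L_i$ is onto with kernel $I_i$. The cocycle identity gives
\begin{equation}\label{homog}
\delta\psi(F_i)\subseteq\sum_{a+b=i-1}\psi(F_a)\otimes\psi(F_b).
\end{equation}

We prove $\psi(I_i)=0$ by induction, starting from $I_0=I_1=0$. By the induction hypothesis, $\psi(F_a)\to L_a$ is bijective for $a<i$. So the right side of \eqref{homog} maps isomorphically onto $\bigoplus_{a+b=i-1}L_a\otimes L_b$. If $r\in I_i$, then $\psi(r)$ has zero image in $L_i$, and therefore $\delta\psi(r)=0$. Hence $\psi(I_i)\subseteq\fs$. Moreover $\psi$ kills $[F,I]_i$ by induction. Thus $\psi(I_i)$ is a submodule of $\fs$ that is a quotient of
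\[I/[F,I]\cong H_2(t\fb[t],\kk).\]
For simple $\fb$, the highest weights of this module are the weights $2\theta-\alpha$ from the proof of Lemma \ref{first}, except for $\mathfrak{sl}_2$, where it is the simple module of dimension $5$ \cite[Theorem 8.6]{GL}. For semisimple $\fb$, the K\"unneth formula adds only tensor products of two distinct simple ideals. None of these modules occurs in $\fs$. So $\psi(I_i)=0$.

Thus $\psi$ induces a Lie algebra map $\fy\to\fg$. It is bijective because its associated graded map is bijective. It preserves the cobrackets of the generators, so it is an isomorphism of Lie bialgebras. Proposition \ref{dictionary}(3) finishes the proof.
\end{proof}

Let $\fb$ be simple, with Casimir tensor $\Omega$. We use the following standard facts about the Yangian (\cite{Dr}, \cite[\S12.1]{CP}). The Hopf algebra $Y(\fb)$ is generated by the primitive elements $x\in\fb$ and by elements $J(x)$ with
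\[\Delta J(x)=J(x)\otimes1+1\otimes J(x)+\tfrac12[x\otimes1,\Omega].\]
Give $x$ degree $0$ and $J(x)$ degree $1$. Then the associated graded Hopf algebra is $U(\fb[t])$, and $\Delta-\Delta^{\mathrm{op}}$ induces a nonzero multiple of the cobracket of $\fb[t]$ defined by \eqref{model}.

We say that an algebra has \emph{subexponential growth} if all its finitely generated subalgebras do. Such an algebra contains no free algebra on two generators. A domain that contains no such free algebra is left and right Ore, because nonzero elements $a,b$ without a nonzero common left (or right) multiple generate a free algebra.

\begin{lemma}\label{yangian}
For simple $\fb$, we have $Q(\fb[t])\cong Y(\fb)$ as Hopf algebras.
\end{lemma}
\begin{proof}
The Yangian is generated by a connected subcoalgebra, so it is connected. The argument of Proposition \ref{dictionary}(2) gives $P(Y(\fb))=\fb$.

A linear combination of words of length at most $n$ in the generators has degree at most $n$ and order at most $2n$. Its symbol in $U(\fb[t])$ has the same two bounds. So the symbol is a combination of PBW monomials of $t$-degree at most $n$ and length at most $2n$. The number of these monomials is at most $e^{C\sqrt n}$ for a constant $C$. Hence $Y(\fb)$ has subexponential growth and is an Ore domain. It is not cocommutative, so Proposition \ref{lift} gives the result.
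\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{main}
Let $H$ be a connected Hopf algebra such that $P(H)$ is semisimple. The following are equivalent.
\begin{enumerate}
\item $H$ has subexponential growth.
\item $H$ contains no free algebra on two generators.
\item $H$ is an Ore domain.
\item $H\cong U(\fa)\otimes Y(\fb_1)\otimes\cdots\otimes Y(\fb_m)$ as Hopf algebras, for a decomposition $P(H)=\fa\oplus\fb_1\oplus\cdots\oplus\fb_m$ into ideals with each $\fb_i$ simple.
\end{enumerate}
\end{theorem}
\begin{proof}
The implications (1)$\Rightarrow$(2)$\Rightarrow$(3) hold for every domain. The implication (3)$\Rightarrow$(4) follows from Proposition \ref{lift} and Lemma \ref{yangian}. If (4) holds, then $H\cong Q(\fa\oplus\fb[t])$ with $\fb=\bigoplus_i\fb_i$. By Proposition \ref{dictionary}(1), $H$ has a filtration whose associated graded algebra is polynomial, with at most $\dim P(H)$ generators in each positive degree. Its $n$th filtered piece has dimension at most $e^{C\sqrt n}$. This gives (1).
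\end{proof}

\begin{corollary}
Let $\fb$ be a simple Lie algebra. Up to isomorphism, $Y(\fb)$ is the only noncocommutative connected Hopf algebra with primitive part $\fb$ that is an Ore domain.
\end{corollary}

\begin{remark}
The equivalent conditions in Theorem \ref{main} are not automatic. Let $X$ be any submodule of $\Lambda^2\fs$, and let $F$ be the free Lie algebra on $X$, with $X$ in degree $1$. The inclusion $X\to\Lambda^2\fs$ extends to a cobracket on $\fs\ltimes F$ that vanishes on $\fs$. Let $\fg$ be the quotient by the largest graded ideal that is a coideal and lies in degrees at least $2$. A homogeneous element of $\ker\delta$ generates an ideal that is a coideal, so $P(\fg)=\fs$ and $L(\fg)=\fg$. Hence $Q(\fg)$ has primitive part $\fs$. If $X\not\subseteq\fs t$, then $Q(\fg)$ is not Ore, by Lemma \ref{first} and the first paragraph of the proof of Proposition \ref{lift}.
\end{remark}

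\section{Properties of connected Hopf algebras}
\subsection{The noetherian property}
Here the primitive part need not be semisimple. The next result reduces Question \ref{q2} for finite-dimensional primitive parts to the case of solvable ones, since the centralizer of a Levi subalgebra is solvable.

\begin{proposition}\label{reduction}
Let $H=Q(\fg)$ be noetherian with $\dim P(H)<\infty$, and let $\fs$ be a Levi subalgebra of $P(H)$. Then $\fg$ has a Lie sub-bialgebra $\fk$ of finite codimension such that $P(\fk)$ is the centralizer of $\fs$ in $P(H)$. The Hopf subalgebra $Q(\fk)$ is noetherian.
\end{proposition}
\begin{proof}
The adjoint action of $\fs$ on $\fg$ commutes with $\delta$ and preserves the finite-dimensional spaces $\fg_{(n)}$. Fix an $\mathfrak{sl}_2$-triple in $\fs$. The eigenvalues of its semisimple element define a $\mathbb Z$-grading of the Lie bialgebra $\fg$, and hence of $H$. Choose a homogeneous adapted basis of $\fg$, whose elements we call letters. Order it so that the letters of degree $\le0$ come first. By Proposition \ref{dictionary}(1), the ordered monomials form a basis of $H$.

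For a word $u$, let $s(u)$ be the largest degree of a final segment of $u$, the empty segment included. If $u$ is ordered, then $s(u)$ is the total degree of its positive letters. To straighten a word $u'yxu''$ with $y>x$, one replaces $yx$ by $xy$ plus words of the same degree and smaller weight. This does not decrease $s$. Indeed, the only final segment whose degree may disappear is $xu''$. If $\deg x\le0$, it is dominated by $u''$. If $\deg x>0$, then also $\deg y>0$, and it is dominated by $yxu''$. Therefore, for each $c>0$, the span $I_c$ of the ordered monomials with $s>c$ is a left ideal.

Suppose there are infinitely many letters $z_1,z_2,\dots$ of degree $c>0$. The left ideal $I_c+Hz_1+\cdots+Hz_r$ is spanned by $I_c$ and the ordered monomials $uz_i$, where $i\le r$ and $u$ has no positive letter. So it does not contain $z_{r+1}$. This contradicts the noetherian property. In particular, $\fg$ is finite-dimensional in degrees $1$ and $2$. Every nontrivial finite-dimensional simple $\mathfrak{sl}_2$-module has $1$ or $2$ as a weight, so $[\mathfrak{sl}_2,\fg]$ is finite-dimensional. As $\fs$ is spanned by finitely many $\mathfrak{sl}_2$-triples, $[\fs,\fg]$ is finite-dimensional.

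We have $\fg=\fg^\fs\oplus[\fs,\fg]$, and dually $\fg^*=(\fg^*)^\fs\oplus A$ with $A=(\fg^\fs)^\perp$ finite-dimensional. Since $[(\fg^*)^\fs,A]\subseteq A$, the ideal of $\fg^*$ generated by $A$ is $A+[A,A]$, which is finite-dimensional. Its annihilator $\fk$ has finite codimension, and it is the largest Lie subcoalgebra of $\fg$ contained in $\fg^\fs$. The Lie subalgebra generated by $\fk$ is again such a subcoalgebra. So $\fk$ is a Lie sub-bialgebra, and $P(\fk)=P(\fg)^\fs$. Finally, a pointed Hopf algebra is free over its Hopf subalgebras \cite{Rad}, so $Q(\fk)$ is noetherian.
\end{proof}

\begin{corollary}\label{noeth}
Let $H$ be a connected Hopf algebra with $\dim P(H)<\infty$.
\begin{enumerate}
\item Suppose that the centralizer of a Levi subalgebra in $P(H)$ has dimension at most $1$. Then $H$ is noetherian if and only if $\GKdim H<\infty$.
\item If $P(H)$ is semisimple, these conditions are also equivalent to $H=U(P(H))$.
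\end{enumerate}
\end{corollary}
\begin{proof}
Write $H=Q(\fg)$. If $\GKdim H<\infty$, then $H$ is noetherian by Proposition \ref{dictionary}(1). Conversely, let $H$ be noetherian and take $\fk$ as in Proposition \ref{reduction}. Since $\Lambda^2P(\fk)=0$, Lemma \ref{layers}(1) gives $\fk=P(\fk)$. So $\fg$ is finite-dimensional, which proves (1). Statement (2) follows from Theorem \ref{main}, because Yangians have infinite GK-dimension.
\end{proof}

The primitive part of $\mathrm{UM}(2s,2s)$ \cite{HW} is the semidirect product of $\mathfrak{sp}_{2s}$ with a Heisenberg Lie algebra. The centralizer of $\mathfrak{sp}_{2s}$ in it is one-dimensional. So Corollary \ref{noeth}(1) applies to every connected Hopf algebra with this primitive part.

\subsection{Iterated crossed products}
A crossed product $K^\tau\#_\sigma J$ of Hopf algebras has $J$ as a Hopf quotient. So an iterated crossed product of enveloping algebras, other than $\kk$, has a cocommutative Hopf quotient other than $\kk$. The following example has no such quotient. It uses an abelian Drinfeld twist of the kind introduced in \cite{Res}, with nilpotent elements in place of semisimple ones.

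\begin{example}\label{counter}
Let $U=U(\mathfrak{sl}_3)$, $a=E_{12}$ and $b=E_{13}$. As $a$ and $b$ are ad-nilpotent, $\ad(a\otimes b)$ is a locally nilpotent derivation of $U\otimes U$. Define an algebra map
\[\Delta'=\exp(\ad(a\otimes b))\circ\Delta:\ U\to U\otimes U.\]
It has the usual counit. Since $a$ and $b$ commute, both of its iterates equal
\[\exp\bigl(\ad(a\otimes b\otimes1+a\otimes1\otimes b+1\otimes a\otimes b)\bigr)\circ(\Delta\otimes\mathrm{id})\Delta.\]
So $H=(U,\Delta')$ is a bialgebra. For $x\in\mathfrak{sl}_3$,
\[\Delta'x=\sum_{n\ge0}\frac1{n!}\bigl((\ad a)^nx\otimes b^n+a^n\otimes(\ad b)^nx\bigr).\]
The elements $a,b$ remain primitive, and $\ad a$, $\ad b$ strictly lower a common flag of $\mathfrak{sl}_3$. Hence $\kk[a]+\kk[b]+\mathfrak{sl}_3$ is a connected subcoalgebra generating $H$. Thus $H$ is a connected Hopf algebra of GK-dimension $8$.

For $x=\frac13\operatorname{diag}(2,-1,-1)$ we get $\Delta'x=x\otimes1+1\otimes x-2a\otimes b$. Let $\pi$ be a Hopf algebra map from $H$ onto a cocommutative Hopf algebra. Then $\pi(a)\otimes\pi(b)=\pi(b)\otimes\pi(a)$, so $\pi(a)$ and $\pi(b)$ are linearly dependent. Since $\mathfrak{sl}_3$ is simple, $\pi$ vanishes on it, and $\pi(H)=\kk$. Therefore $H$ is not an iterated crossed product of enveloping algebras, and the answer to Question \ref{q1} is negative.
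\end{example}

By Proposition \ref{reduction}, what remains of Question \ref{q2} for finite-dimensional primitive parts is the following.

\begin{que}
Let $H$ be a noetherian connected Hopf algebra whose primitive part is finite-dimensional and solvable. Is $\GKdim H$ finite?
\end{que}

\end{document}
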